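\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm, amssymb}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{clm}[pro]{Claim}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{quest}[pro]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}

\newcommand{\bdy}{\partial}
\newcommand{\NN}{\mathcal N}
\newcommand{\mn}{\mathsf m}
\newcommand{\mx}{\mathsf M}

\title{Normalizing Bridge Spheres: Thin Position is in NP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that computes the bridge number, the width and the trunk of any knot or link, and we show that upper bounds for these invariants can be certified in polynomial time. For the trunk of links the decision problem is NP-complete. The main step is an exponential bound, up to homeomorphism, on the weight of a strongly irreducible surface with prescribed boundary. No hypothesis on tori is needed.
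\end{abstract}
\maketitle

\section{Introduction}

Haken turned Kneser's normal surfaces into a tool for algorithms \cite{haken}. His method has two steps. One first puts the surface being sought into a normal form, and then bounds its {\it weight}, the number of points in which it meets the edges of the triangulation. When the bound is exponential, the surface can be written down with polynomially many digits. This is how Hass, Lagarias and Pippenger placed unknot recognition in NP \cite{HLP}.

Heegaard surfaces and bridge spheres are compressible, and for them the first step is due to Rubinstein \cite{rubinstein} and Stocking \cite{stocking}: a strongly irreducible surface can be made {\it almost normal}. Versions for surfaces with boundary were given by Wilson \cite{wilson} and by Bachman, Derby-Talbot and Sedgwick \cite{BDS}. Bachman extended the theory to topologically minimal surfaces of every index. His series ends by showing that, for each index, only finitely many kinds of pieces can occur in a tetrahedron \cite{bachman}, and its stated motivation is to make algorithmic and finiteness results possible.

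A finite list of pieces does not limit how often each piece is used. Normal tori can be added to a surface without changing its Euler characteristic, and this obstructs the second step. In computing Heegaard genus, Lackenby avoided the difficulty with angled triangulations of simple manifolds \cite{lackenby-genus}, and Li overcame it for closed atoroidal manifolds \cite{li}. Coward computed the bridge number of hyperbolic knots \cite{coward}. Heath and Kobayashi gave a search method for thin positions, which takes as given the essential meridional planar surfaces of the link and the bridge indices of certain spatial graphs \cite{HK}. We know of no earlier algorithm for the bridge number of an arbitrary knot, and of none for width or trunk.

In this paper we carry out the second step for surfaces of index zero and one with prescribed boundary, and so compute all three invariants. A {\it Morse position} of a link in $S^3$ is a representative on which the standard height function is Morse, with distinct critical values. Its {\it word} $\omega$ lists the critical points from bottom to top, with $\mn$ for a minimum and $\mx$ for a maximum. A level sphere just above the $i$th critical point meets the link in $n_i(\omega)$ points, where $n_i(\omega)$ is twice the excess of $\mn$ over $\mx$ among the first $i$ letters. The {\it bridge number} \cite{schubert}, the {\it width} \cite{gabai} and the {\it trunk} \cite{ozawa} of the link are the minima, over all Morse positions, of
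\[\#\{\mbox{letters }\mx\},\qquad \sum_i n_i(\omega),\qquad \max_i n_i(\omega).\]
A position of least width is called {\it thin}. The {\it size} of a diagram is the number of its crossings plus the number of components of the link.

\begin{thm}
\label{t:words}
The following problem is in NP. Given a link diagram and a word $\omega$, does the link have a Morse position with word $\omega$?
\end{thm}

Theorem \ref{t:words} rests on the next result, which holds in any irreducible 3-manifold. The terms are defined in Section \ref{s:definitions}. Briefly, a surface is {\it pinned} if its boundary is as simple as possible, and $b(S)$ is the rank of $H_1(S;\mathbb Z/2)$.

\begin{thm}
\label{t:summary}
There is a polynomial $p$ with the following property. Let $S$ be a pinned surface in a compact, orientable, irreducible 3-manifold $M$ triangulated with $t$ tetrahedra, and let $b=b(S)$.
\begin{enumerate}
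\item If $S$ is incompressible, then a homeomorphism of $M$ fixed on $\bdy M$ takes $S$ to a normal surface of weight at most $2^{p(t,b)}$.
\item If $S$ is strongly irreducible, then the same is true after passing to a refinement of the triangulation, with at most $p(t,b)$ tetrahedra, in which the resulting surface is still pinned.
\end{enumerate}
\end{thm}

The homeomorphism cannot in general be replaced by an isotopy, since twisting along a torus can produce infinitely many isotopy classes.

\begin{cor}
\label{c:invariants}
For each of bridge number, width and trunk, deciding whether the invariant of a link is at most a given integer is in NP. All three invariants can be computed from a diagram of size $c$ in time $2^{c^{O(1)}}$.
\end{cor}

\begin{proof}
The diagram provides a Morse position with $O(c)$ critical points. So the bridge number and trunk are $O(c)$, and the width is $O(c^2)$. At least half of the numbers $n_i(\omega)$ are positive, so a thin position has $O(c^2)$ critical points. By Proposition \ref{p:trunk}, so does some position of least trunk. In each case we may guess an optimal word together with the certificate of Theorem \ref{t:words}. To compute the invariants, try all words and certificates.
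\end{proof}

\begin{cor}
\label{c:complete}
The problem of Theorem \ref{t:words} is NP-complete, and so is deciding whether the trunk of a link is at most a given integer.
\end{cor}

\begin{proof}
An {\it interval model} for a graph $G$ assigns an open interval to each vertex, so that adjacent vertices have overlapping intervals. Let $\kappa(G)$ be the least possible maximum number of intervals through a point. This is the pathwidth of $G$ plus one. Deciding whether $\kappa(G)\le k$ is NP-hard for planar graphs of maximum degree three in which no two vertices of degree three are adjacent. Indeed, computing the search number of planar graphs of maximum degree three is NP-hard \cite{MS}, and the search number is the pathwidth of the graph obtained by subdividing each edge twice \cite{EST, kinnersley}.

Given such a $G$, draw a circle in the plane for each vertex. Let the circles of adjacent vertices overlap in a bigon, and make the bigon a clasp. Call the resulting link $L_G$. In any Morse position, linked components occupy overlapping ranges of heights. These ranges form an interval model, so the trunk is at least $2\kappa(G)$.

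Conversely, take an optimal model $\{I_u\}$ and choose distinct heights $z_e\in I_u\cap I_v$ for the edges $e=uv$. On the circle of $u$ choose a function with values in $I_u$, with one minimum and one maximum, and close to $z_e$ along each clasp $e$. This is possible since there are at most three clasps. Put the two extrema next to the lowest and highest clasps. Along each of these clasps the function may then be made to increase or to decrease, as we please. Every clasp is lowest or highest for an endpoint of degree at most two. Make that strand the steeper one, sloping in the direction that the two crossings require. Lifting the circles by these functions gives a Morse position of $L_G$ with trunk $2\kappa(G)$, and with one maximum on each component.

If $G$ has $r\ge k$ vertices, it follows from Lemma \ref{l:realize} that $\kappa(G)\le k$ if and only if $L_G$ has a Morse position with word $\mn^k(\mx\mn)^{r-k}\mx^k$.
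\end{proof}

We do not prove hardness for bridge number or width, or for the trunk of knots.

Section \ref{s:incompressible} proves the first part of Theorem \ref{t:summary}. It builds on the branched surfaces of Floyd and Oertel \cite{FO} and the exchange arguments of Jaco and Oertel \cite{JO}. The idea of shortening a surface by untangling curves comes from Matou\v sek, Sedgwick, Tancer and Wagner \cite{MSTW2}. Section \ref{s:almost} adapts the normalization argument of \cite{BDS} to pinned surfaces. Section \ref{s:trade} contains the main new idea: after a small part of a strongly irreducible surface is frozen, the rest is controlled by an incompressible surface. Section \ref{s:thinning} thins a Morse position in the manner of Scharlemann--Thompson \cite{ST} and Hayashi--Shimokawa \cite{HS}, and Section \ref{s:certificate} assembles the certificate.

\section{Pinned surfaces in triangulated 3-manifolds}
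\label{s:definitions}

All 3-manifolds are compact and orientable, and are connected unless they arise by cutting. All triangulations are simplicial. Surfaces are properly embedded, but may be disconnected or one-sided. The weight of a surface $F$ is denoted $w(F)$.

\begin{dfn}
A simple closed curve on a surface is {\it trivial} if it bounds a disk there, and {\it essential} otherwise. A {\it compressing disk} for $F$ meets $F$ only in its boundary, which is essential. If there is no such disk then $F$ is {\it incompressible}. A connected, separating surface is {\it strongly irreducible} if it has compressing disks on both sides, and any two on opposite sides intersect \cite{CG}.
\end{dfn}

\begin{dfn}
A surface in a triangulated 3-manifold $M$ is {\it pinned} if it has no closed components, and its boundary is a system of normal curves that meets each edge of $\bdy M$ at most once.
\end{dfn}

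\begin{dfn}
A {\it refinement} of a triangulation is a triangulation of the same manifold in which every old simplex is a subcomplex.
\end{dfn}

An {\it almost normal} surface consists of normal disks and one exceptional piece, which is an octagon or a pair of normal disks joined by an unknotted tube.

\begin{dfn}
Let $F$ be normal or almost normal, and either closed or pinned. Use the handle structure dual to the triangulation. There is a product region between two adjacent parallel normal disks, between two adjacent parallel arcs in a face, and between two consecutive points of $F$ on an edge. These regions fit together to form an $I$-bundle, the {\it parallelity bundle} $P(F)$ (see \cite{lackenby}). The rest of the manifold cut along $F$ is the {\it guts}. A normal disk or arc is {\it outer} on a given side if it has no parallel copy on that side.
\end{dfn}

The bundle $P(F)$ misses $\bdy M$. If there are $t$ tetrahedra then the guts consist of $O(t)$ handles, whatever the weight of $F$. In particular the vertical boundary of $P(F)$ consists of $O(t)$ annuli. There is a refinement, of size polynomial in $t$, in which the guts and a neighborhood in $F$ of their boundary are subcomplexes.

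\begin{lem}
\label{l:refine}
Suppose $F$ is pinned and two-sided, and consists of normal disks together with exceptional pieces made from $q$ flat triangles in all. Then $F$ is pinned and normal in a refinement of size polynomial in $t$ and $q$. Its weight grows by at most a polynomial factor.
\end{lem}

\begin{proof}
Thicken each family of parallel normal disks, and each exceptional piece, to a product in which the sheets of $F$ are level sets. Treat each disk that meets $\bdy M$ as a family by itself, and let the interval coordinates agree up to affine maps where two products meet. There are polynomially many products, each of polynomial size. Triangulate them and their complement so that the interval coordinate is affine on each simplex and no vertex lies on $F$. A level set of an affine function on a tetrahedron is a normal disk.
\end{proof}

\begin{pro}
\label{p:cut}
Given the normal coordinates of a two-sided, pinned, normal surface $F$, one can triangulate the manifold cut along $F$, with the copies of $F$ as subcomplexes and the curves $\bdy F$ identified. The time needed is polynomial in $t$, $b(F)$ and $\log w(F)$.
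\end{pro}

This is a consequence of Lackenby's algorithm \cite[Theorem 9.3]{lackenby}, which finds the guts, the topological type of each component of $P(F)$, and its attaching annuli. One then triangulates these components and glues them in, as Haraway and Hoffman do for connected $F$ \cite{HH}. Connectedness serves only to bound the topology of $P(F)$. For a pinned surface this is bounded in terms of $t$ and $b(F)$, since there are $O(t)$ components. We also use the algorithm of Agol, Hass and Thurston, which finds the components of a normal surface and their topology in time polynomial in $t$ and $\log w(F)$ \cite[Corollary 17]{AHT}.

Our last tool is two-dimensional. Matou\v sek, Sedgwick, Tancer and Wagner proved the following \cite{MSTW}. Given systems of $i$ and $j$ disjoint arcs on a compact surface, orientable or not, there is a homeomorphism fixed on the boundary after which the first system crosses the second $O((i+j)^4)$ times. We need a bound that is linear in the size of one system.

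\begin{lem}
\label{l:untangle}
Let $\Sigma$ be a disk with $\beta$ bands attached, and let $\gamma$ be a system of disjoint arcs with $e$ endpoints. Then some homeomorphism fixed on $\bdy\Sigma$ takes $\gamma$ to a system that crosses the cocore of each band at most $Ce$ times, where $C=O((\beta+1)^4)$.
\end{lem}

\begin{proof}
If endpoints are allowed to slide, the essential arcs of $\gamma$ fall into $O(\beta)$ parallel families. Isotope $\Sigma$, moving its boundary, so that these families become thin and the inessential arcs become tiny, with all endpoints away from the cocores. Apply the theorem just quoted to the cocores and one arc from each family. Finally, restore the identity on $\bdy\Sigma$ by an isotopy in a collar that moves each point less than twice around its boundary circle. This adds a bounded number of crossings with each cocore for each endpoint.
\end{proof}

\section{Bounding the weight of an incompressible surface}
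\label{s:incompressible}

In this section we prove the first part of Theorem \ref{t:summary}, in the following form.

\begin{thm}
\label{t:incompressible}
Let $\Phi$ be a pinned, incompressible surface in an irreducible 3-manifold $N$ with $n$ tetrahedra, and let $b=b(\Phi)$. Then a homeomorphism fixed on $\bdy N$ takes $\Phi$ to a normal surface of weight at most $2^{O(n(n+b)\log(n+b+1))}$.
\end{thm}

Call two surfaces {\it equivalent} if they differ by a homeomorphism fixed on $\bdy N$. The usual normalization procedure can be carried out relative to $\bdy\Phi$ and does not increase weight. This is because a curve that meets an edge twice must do so at an interior edge. So we may assume that $\Phi$ is normal and has least weight among all equivalent surfaces. Subject to this, we assume that its vector $x$ of normal coordinates is lexicographically least.

Let $\NN$ be the union of $P(\Phi)$ and a thin neighborhood of $\Phi$. It is foliated by intervals, and collapsing them gives a branched surface $B$. Surfaces in $\NN$ transverse to the fibers are normal, and every normal surface built from the disk types of $\Phi$ can be placed in this way. A union of fibers or subintervals of fibers is called {\it vertical}.

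\begin{lem}
\label{l:disks}
Let $A$ be a vertical annulus in $P(\Phi)$ that misses the edges and has disjoint boundary curves $c$ and $c'$. If $c$ bounds a disk $D\subset\Phi$, then $c'$ bounds a disk $D'\subset\Phi$. The two disks are disjoint, lie on the same side of $A$, and cover each point of $B$ the same number of times.
\end{lem}

\begin{proof}
Either $c'\subset D$, or $D\cup A$ can be pushed off $\Phi$ to a disk bounded by $c'$. So $D'$ exists, and by symmetry we may assume $D'\not\subset D$. Replacing $D'$ by a copy of $D\cup A$ is an isotopy, since $N$ is irreducible and $\Phi$ has no closed components. Hence $w(D')\le w(D)$. The reverse inequality is clear if $D\subset D'$, and follows by symmetry if the disks are disjoint. Thus $w(D)=w(D')$.

Suppose the disks lie on opposite sides of $A$. Then $A$ crosses a face, for otherwise they would be parallel subdisks of normal disks. Among the fibers of $A$ that join one family of parallel arcs in this face, slide the one nearest to an edge across that edge. One disk gains a point and the other loses one. This contradicts the equality of weights for the new annulus.

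So the disks lie on the same side, and the replacement yields a normal surface. If $D\subset D'$, its coordinates are those of $\Phi$ minus those of the normal torus $(D'-D)\cup A$, and it is lighter than $\Phi$. So the disks are disjoint. The two possible replacements now yield least weight normal surfaces with coordinates $x+\delta$ and $x-\delta$. By the choice of $x$ we have $\delta=0$, which is the last assertion.
\end{proof}

Suppose $\Phi=F+R$, where $R$ is a closed, two-sided normal surface. Put $F$ and $R$ in general position in $\NN$. Then $\Phi$ is recovered by cutting along the double curves and regluing so as to stay transverse to the fibers. Each double curve leaves a vertical annulus in $P(\Phi)$, bounded by two {\it trace curves}. These cut $\Phi$ into {\it patches}, each of which comes from $F$ or from $R$. The next lemma is a version of \cite[Lemma 2.1]{JO}.

\begin{lem}
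\label{l:reduce}
By repeatedly exchanging a disk patch of $F$ with a disk patch of $R$ that has the same boundary, we can arrange that every trace curve is essential in $\Phi$. This changes neither summand's normal coordinates, and removes exactly the double curves that are trivial in $R$. Moreover, no component of $R$ is a sphere or lies in a ball.
\end{lem}

\begin{proof}
Give $B$ a measure of positive density, and use it to measure area in $\Phi$. Among disks in $\Phi$ bounded by trace curves, let $D$ have least area. By Lemma \ref{l:disks} the companion trace curve bounds a disk $D'$ of the same area. So neither disk contains another trace curve, and both are patches. They lie on the same side of the annulus, so one comes from $F$ and the other from $R$. Exchanging them removes a double curve that is trivial in $R$, and by Lemma \ref{l:disks} it preserves coordinates. When the process stops no patch is a disk bounded by a trace curve, so no remaining double curve is trivial in $R$.

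As $\Phi$ has no closed components, each component of $R$ still contains a double curve. So it is not a sphere. If it were in a ball, then an essential curve of $\Phi$ would lie in a ball. We could then surger $\Phi$ off the boundary of this ball, discarding spheres, without disturbing the curve. This would leave a component of $\Phi$ inside the ball, which is impossible.
\end{proof}

\begin{dfn}
A {\it stack} is a sequence of simple closed curves $c_1,\dots,c_m$ on $\Phi$ that miss the edges and have the following properties. Each passes through a cycle of distinct normal disks, and no disk is used by two of them. The curve $c_{i+1}$ runs through the disks that are adjacent and parallel to those used by $c_i$, always on the same side. Thus the curves lie consecutively on a vertical annulus.
\end{dfn}

\begin{lem}
\label{l:stack}
A stack of essential curves has at most $m_0$ members, where $\log m_0=O((n+b)\log(n+b+1))$.
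\end{lem}

\begin{proof}
Let $A$ be the vertical annulus containing the stack. Each $c_i$ has a left and a right {\it side}, according to the sides of $A$. Cut $\Phi$ along the stack. A piece is {\it good} if it is an annulus bounded by two sides, meets no outer normal disk, and is not adjacent to $c_1$ or $c_m$. A side is good if its piece is.

No side bounds a disk piece. The pieces that have negative Euler characteristic, or are M\"obius bands, or meet $\bdy\Phi$, therefore account for $O(n+b)$ sides. There are $O(n)$ outer disks. So the number $e_0$ of sides that are not good is $O(n+b)$.

Every good piece has positive weight. Indeed, the complement of the edges in $\Phi$ retracts to the graph dual to the normal disks, and the $c_i$ are disjoint cycles in this graph, so no two of them are homotopic there. A piece bounded by both sides of one $c_i$ would give a closed component of $\Phi$.

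A good piece has a parallel copy in $\Phi$ on each side. So if the left sides of $c_i$ and $c_{i+1}$ are both good, their pieces are normally parallel, and end at consecutive good sides. The same holds on the right. Thus the maximal runs of consecutive good sides are matched in pairs by families of parallel annuli. If a run is matched with itself then its order is reversed, and we split it in the middle. We obtain $\beta=O(n+b)$ {\it bands}. Each is a product, annulus $\times$ interval, joining two disjoint runs. The {\it size} of a band is the number of good pieces in it.

Let $C$ be the constant of Lemma \ref{l:untangle} for $\beta$ bands, and let $K=C(2\beta+1)$. For some $j\le\beta$ and $\nu=e_0K^j$, no band has size in $(\nu,K\nu]$. Call a band {\it large} if its size exceeds $K\nu$. At most $e=(2\beta+1)\nu$ sides do not belong to large bands. If there are no large bands then $2m\le e$, which is the desired bound.

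Otherwise let $Y$ be a thin neighborhood of the union of $A$ and the large bands. This is a circle bundle over a surface $\Sigma$, made of a disk that comes from $A$ and one band for each large band. The surface $\Phi\cap Y$ is the preimage of a system $\gamma$ of arcs with at most $e$ endpoints. Since $Y$ is orientable, it is the quotient of $\widetilde\Sigma\times S^1$ by the diagonal involution, where $\widetilde\Sigma$ is the orientation cover and the involution reflects $S^1$. So the homeomorphism of Lemma \ref{l:untangle} lifts to a homeomorphism of $Y$ fixed on $\bdy Y$. Extend it by the identity. After an isotopy, the image of $\Phi$ meets each large band in at most $Ce\le K\nu$ level annuli, which is fewer than before. The level annuli of one band all have the same positive weight, and the neighborhood of $A$ misses the edges. We have found a lighter surface equivalent to $\Phi$, a contradiction.
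\end{proof}

\begin{proof}[Proof of Theorem \ref{t:incompressible}]
The surface $\Phi$ uses at most $5n$ disk types. Write $x=\sum\lambda_iV_i$, with at most $5n$ terms, where the $\lambda_i$ are positive reals and the $V_i$ are vertex solutions of the matching equations. The coordinates of $V_i$ are at most $2^{7n}$ \cite[Lemma 6.1]{HLP}.

If $V_i$ has boundary then $\lambda_i\le1$, since $\Phi$ is pinned. If $\lambda_i\ge2$ then $2V_i$ is a closed, two-sided summand of $\Phi$, so $\chi(V_i)\le0$ by Lemma \ref{l:reduce}. Euler characteristic is linear and $\chi(\Phi)\ge-b$. So there is a number $\mu_0=b+2^{O(n)}\ge2$ such that $V_i$ is closed with $\chi(V_i)=0$ whenever $\lambda_i>\mu_0$.

Let $\Lambda$ be a large number, to be fixed shortly. For some $j\le5n$ and $\mu=\mu_0\Lambda^j$, no $\lambda_i$ lies in $(\mu,\Lambda\mu]$. We will show that no $\lambda_i$ exceeds $\Lambda\mu$. Suppose otherwise, and put
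\[R=2\sum_{\lambda_i>\Lambda\mu}V_i.\]
This is a closed, two-sided summand with $\chi(R)=0$ and no spheres, so it is a union of tori. Its coordinates are at most $\rho=10n2^{7n}$. Call a disk type {\it heavy} if it occurs in $R$. Then $\Phi$ has at least $\Lambda\mu$ disks of each heavy type, and at most $\ell=5n2^{7n}\mu$ of each other type. We choose $\Lambda$ so that
\[\Lambda\mu/4>m_0+1+20n\ell+10n\ell\rho .\]
This can be done independently of $\mu$, with $\log\Lambda=O((n+b)\log(n+b+1))$. The contradiction that follows will therefore prove the theorem.

\begin{clm}
Some component $R'$ of $R$ contains an essential simple closed curve $c$ such that, on one side of $R'$, every normal disk and arc crossed by $c$ is outer in $R$.
\end{clm}

\begin{proof}
Let $X$ be a component of $N$ cut along $R$ that meets $\bdy N$. On each torus of $\bdy X$ that comes from $R$, the outer disks and outer arcs form a thickened graph. Its complement consists of disks and the horizontal boundary of $P(R)$. If the graph has an essential cycle then it has a simple one, and we are done.

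If not, then $P(R)\cap X$ has a component $Q$ whose horizontal boundary consists of one or two tori with disks removed. Each vertical annulus of $Q$, together with two of these disks, forms a sphere. This sphere bounds a ball. The ball lies on the side away from $Q$, since no component of $R$ lies in a ball. So $X$ is contained in the union of $Q$ and these balls, and misses $\bdy N$. This is a contradiction.
\end{proof}

We take $c$ to be a simple cycle of normal disks, as in the claim. Its length is at most $10n$. For each disk that it crosses, number the disks of $\Phi$ of that type starting from the outer side, and call this number the {\it depth}. Consider a face crossed by $c$. Any disk type whose arcs in that face lie further out is not heavy, because the arc of $R$ is outer. So on crossing the face, the depth of a sheet of $\Phi$ changes by a fixed amount, of absolute value at most $\ell$. Let $d$ be the total change around $c$, so that $|d|\le10n\ell$. These changes are unaffected by subtracting copies of $R'$ from $\Phi$. We will subtract at most $10n\ell$ copies, and only use depths below $\Lambda\mu/4$. So the sheets we follow never leave the heavy types, and those counted from opposite ends of one type stay apart.

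\bigskip

\noindent{\it Case 1. $d=0$.} The sheets starting at $m_0+1$ consecutive depths just beyond $10n\ell$ close up to form a stack. Write $\Phi=F+R'$, and slide $R'$ along the fibers so that $c$ lies between two sheets of $F$ at such a depth. Then $c$ misses $F$, and becomes a curve of the stack in the sum. Apply Lemma \ref{l:reduce}. The curve $c$ is undisturbed, since it is essential in $R'$. It ends up as the core of an annular patch, whose boundary is essential in $\Phi$. So $c$ is essential in $\Phi$. By Lemma \ref{l:disks} so is every curve of the stack. This contradicts Lemma \ref{l:stack}.

\bigskip

\noindent{\it Case 2. $d\ne0$.} Write $\Phi=F+|d|R'$. In the vertical annulus over $c$ the sheets of $F$ form $|d|$ spirals. Slide $R'$ along the fibers so that $c$ crosses $F$ exactly $|d|$ times, always in the same direction. Coorient each curve of $F\cap R'$ in $R'$ by the direction in which $R'$ rises through $F$. Then $c$ crosses these curves only positively. Since $R'$ is a torus, the essential curves of $F\cap R'$ are parallel and coherently cooriented, and their number $k$ divides $d$.

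Apply Lemma \ref{l:reduce} to $F$ and $|d|$ close parallel copies of $R'$, and keep one of the resulting tori. It is normally isotopic to $R'$, and it meets the new copy of $F$ in exactly $k$ coherently cooriented essential curves. Near this torus $F$ consists of $k$ annuli crossing a product $T^2\times I$. Adding one level torus shifts the ends of these annuli by one position, all in the same direction. Adding $|d|$ level tori therefore performs $|d|/k$ full Dehn twists. So $F$ is equivalent to $\Phi$, and is lighter. This is again a contradiction.
\end{proof}

\section{Almost normal surfaces with pinned boundary}
\label{s:almost}

For this section and the next, $S$ is a pinned, strongly irreducible surface in an irreducible 3-manifold $M$ with $t$ tetrahedra. Its sides are labelled $+$ and $-$. Both are irreducible, as $S$ cannot lie in a ball. All isotopies fix $\bdy M$.

\begin{pro}
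\label{p:almost}
$S$ is isotopic to a normal or almost normal surface.
\end{pro}

The corresponding theorem of \cite{BDS} assumes that $S$ is also $\bdy$-strongly irreducible and that $\bdy M$ is incompressible. Pinning makes both assumptions unnecessary. Since we need this, we give the proof.

Let $\Gamma$ be the 1-skeleton. A sphere that misses $\Gamma$ bounds a ball that misses $\Gamma$. A {\it position} is a surface $F$ isotopic to $S$ and transverse to $\Gamma$, taken up to isotopy through such surfaces. A {\it relative disk} is a compressing disk for $F-\Gamma$ in $M-\Gamma$. An {\it edge-compressing disk} is bounded by an arc of $F$ and a subarc of an edge, and otherwise misses $F\cup\Gamma$. The edge is interior, since $F$ is pinned. The frontier of a neighborhood of an edge-compressing disk, on its side of $F$, is a relative disk called its {\it cap}.

\begin{lem}
\label{l:position}
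There is a position $F$ for which one of the following holds.
\begin{enumerate}
\item There are no relative disks.
\item There are relative disks on both sides, and any two relative or edge-compressing disks on opposite sides meet away from $\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume every position has a relative disk. Call such a disk $D$ {\it true} if $\bdy D$ is essential in $F$, and {\it false} otherwise. Surgering along a false disk and discarding the sphere gives a lighter position $F/D$. A sign is a {\it fate} of $F$ if some sequence of false surgeries, possibly empty, leads to a position with a true disk on that side. Every position has a fate, and the fates of $F/D$ are among those of $F$.

Take a compressing disk for $S$ on the $+$ side. We can remove its intersections with $\Gamma$ by pushing fingers of $S$ along arcs in the disk, and each finger move is undone by a false surgery. The same is true on the $-$ side. So a position with fate $+$ is joined to a position with fate $-$ by false surgeries and their inverses. Hence some position has both fates. Let $F$ be a lightest one.

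Color each true disk of $F$ by its side, and each false disk $D$ by the unique fate of $F/D$. Both colors occur. We claim that disjoint disks $D$ and $D'$ have the same color. If both are true, this is strong irreducibility. If only $D'$ is true, it survives as a true disk for $F/D$. If both are false, then $F/D$ and $F/D'$ lead by at most one more false surgery to a common position. It is obtained by surgering along both disks if their boundaries bound disjoint disks in $F$, and along the outer one if these disks are nested.

By the usual outermost arc surgery, any two relative disks on one side are joined by a sequence in which consecutive disks are disjoint. So each side has a single color, and the two sides have different colors. It follows that disks on opposite sides cannot be disjoint, where we replace edge-compressing disks by their caps. Nor can two edge-compressing disks on opposite sides meet only in a point of $\Gamma$. In that case pushing $F$ across either one gives the same position, so their caps would have the same color.
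\end{proof}

\begin{proof}[Proof of Proposition \ref{p:almost}]
Let $F$ be as in Lemma \ref{l:position}, and transverse to the faces. A relative or edge-compressing disk is {\it local} if its intersection with $F$ misses the interiors of the faces. The {\it labels} of $F$ are the sides on which it has local disks.

Call a component of the intersection of $F$ with a face {\it bad} if it is an arc with both ends on one edge, or a circle that is essential in $F-\Gamma$. If there is a bad curve, choose one that cuts off a disk in the face containing no others. After surgery to remove inessential circles, this disk becomes a relative or edge-compressing disk. Pushing its boundary off the face makes it local. Its boundary can be kept disjoint, away from $\Gamma$, from that of any other local disk. So in this case $F$ has exactly one label.

\begin{clm}
$F$ can be isotoped, away from $\Gamma$, to have no label or both labels.
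\end{clm}

\begin{proof}
In the first case of Lemma \ref{l:position} there are no labels. In the second, we can shrink a relative disk on either side until it is local. So there is a generic isotopy from a surface with label $+$ to one with label $-$. It suffices to show that the label cannot switch at a single tangency with a face.

Suppose there is a bad curve just before or just after the tangency. When we push its boundary off the face as above, choose the direction away from the point of tangency. The resulting disk is local at both times, so there is a common label. Now suppose there is no bad curve at either time. Then the tangency is not a saddle joining two arcs, since one of its resolutions would contain an arc with both ends on one edge. So the arcs change only by an isotopy of $F-\Gamma$, and all circles are inessential. Such circles do not affect the labels, so the labels do not change.
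\end{proof}

There are now no bad curves. Remove the inessential circles by surgery, which does not affect the labels. Then $F$ meets the faces in normal arcs. A standard innermost disk argument moves each local disk into a single tetrahedron. Conversely, any compressing or edge-compressing disk for the part of $F$ in a tetrahedron is local.

In a tetrahedron with no such disks, the pieces of $F$ are normal disks. So if there are no labels, $F$ is normal. If there are both labels, then by Lemma \ref{l:position} all local disks lie in one tetrahedron. There they occur on both sides, and any two on opposite sides meet away from the edges. In the terminology of \cite{bachman}, the part of $F$ in this tetrahedron has local index one. Such a surface consists of normal disks and either one octagon or one pair of normal disks joined by an unknotted tube, by \cite[Section 5]{BDS} or the case $n=1$ of \cite[Theorem 1.1]{bachman}.
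\end{proof}

\section{Trading strong irreducibility for incompressibility}
\label{s:trade}

We now prove the second part of Theorem \ref{t:summary}. By Proposition \ref{p:almost} we may assume that $S$ is normal or almost normal. Its weight may be enormous, but its guts are small. We will use the following standard fact twice: if $\Phi\subset N$ is incompressible, and $N$ cut along $\Phi$ is irreducible, then $N$ is irreducible.

\begin{dfn}
Let $H$ be a side of $S$. A {\it cusp curve} of $H$ is a boundary component of one of the annuli in which $P(S)\cap H$ meets the guts. A curve on $S$ {\it compresses in $H$} if it bounds a compressing disk there.
\end{dfn}

\begin{lem}
\label{l:both}
If each side has a cusp curve that compresses in that side, then the second conclusion of Theorem \ref{t:summary} holds.
\end{lem}

\begin{proof}
The two curves intersect, so their union $K$ is connected. Let $Z$ be a regular neighborhood of $K$ in $M$, let $N$ be the closure of $M-Z$, and let $\Phi=S\cap N$.

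Suppose a curve of $\Phi$ bounds a disk in $N$ whose interior misses $\Phi$. The curve misses compressing curves for both sides, so it is trivial in $S$. The disk that it bounds in $S$ cannot contain $K$, and so lies in $\Phi$. Thus $\Phi$ is incompressible. Cutting $N$ along $\Phi$ gives copies of the two sides of $S$, so $N$ is irreducible.

Since $K$ lies in the boundary of the guts, there is a refinement of polynomial size in which $Z$ is a subcomplex, $S\cap Z$ is normal of polynomial weight, and $\Phi$ is pinned. Also $b(\Phi)$ is polynomial in $t$ and $b(S)$. Apply Theorem \ref{t:incompressible} to $\Phi$, and extend the homeomorphism over $Z$ by the identity.
\end{proof}

From now on we assume that $H$ is a side of $S$ in which none of its cusp curves compresses. We will describe $H$ itself as a small piece together with a thickened incompressible surface.

\begin{dfn}
Let $Z$ be a union of components of the guts in $H$ that contains $H\cap\bdy M$, and let $N$ be the closure of $M-Z$. Let $\Phi\subset N$ be a surface bounded by the cores of the vertical annuli in $\bdy Z$. Let $\Phi^\circ$ be obtained from $\Phi$ by deleting finitely many disks, called {\it holes}. Attach to $Z$, along the vertical annuli, a thin $I$-bundle neighborhood of $\Phi^\circ$. We say $(Z,\Phi^\circ)$ is a {\it presentation} if the resulting submanifold is isotopic to $H$, and no boundary curve of these annuli compresses in it.
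\end{dfn}

There is a presentation with no holes, in which $Z$ is all of the guts in $H$ and $\Phi$ is the zero section of $P(S)\cap H$. In any presentation $\Phi$ has no closed components, since $H$ is connected and $Z\ne\emptyset$.

\begin{lem}
\label{l:presentation}
There is a presentation in which $\Phi$ is incompressible in $N$, and both $b(\Phi)$ and the number of holes are $O(t+b(S))$.
\end{lem}

\begin{proof}
Let the complexity of a presentation be $b(\Phi)$ plus the number of components of $\Phi$. For the presentation above this is $O(t+b(S))$, since the horizontal boundary of $P(S)\cap H$ is a subsurface of $S$ with $O(t)$ boundary curves. We show that if $\Phi$ is compressible, then the complexity can be lowered at the cost of at most one more hole.

Rename so that $H$ is the submanifold defined by the given presentation, and $S$ is its frontier. Let $E$ be a compressing disk for $\Phi$ whose boundary $\alpha$ misses the holes. Let $A\subset H$ be the vertical annulus over $\alpha$. Its boundary curves are $c$ and $c'$, where $c$ bounds a subdisk of $E$ on the other side of $S$.

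\begin{clm}
If $c$ is essential in $S$, then $A$ is parallel in $H$ to an annulus of $S$.
\end{clm}

\begin{proof}
By strong irreducibility, every compressing disk in $H$ meets $c$. In particular $A$ is incompressible in $H$. Choose a compressing disk in $H$ that meets $A$ minimally. The intersection consists of spanning arcs of $A$, and is not empty. An outermost arc gives a $\bdy$-compression of $A$. This turns $A$ into a disk that can be made disjoint from $c$, and so is parallel into $S$. The annulus $A$ is recovered from this disk by attaching a band. The band lies outside the ball of parallelism, since $A$ is incompressible. The claim follows.
\end{proof}

\begin{clm}
If $c$ is trivial in $S$, then so is $c'$.
\end{clm}

\begin{proof}
Suppose $c$ bounds a disk $D\subset S$ and $c'$ is essential, so that $c'$ misses $D$. Let $\Psi$ be the component of $\Phi^\circ$ cut along $\alpha$ on the side toward which $D$ points. The part of $S$ that runs over $\Psi$ starting from $c$ lies in $D$. If $\Psi$ had a hole, or were one-sided, or met $\alpha$ from both sides, this part would reach $c'$ or the far side of $c$. So the $I$-bundle over $\Psi$ is a product over a planar surface, with one face in $D$.

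The boundary curves of this face other than $c$ are cusp curves in $D$, and so are trivial. The corresponding cusp curves on the opposite face are therefore null-homotopic in $H$. They do not compress in $H$, so by Dehn's lemma they are trivial in $S$. Thus $c'$ cobounds a planar subsurface of $S$ with trivial curves. So $c'$ is trivial, a contradiction.
\end{proof}

We deduce that $A$ cuts off from $H$ a region $U$, disjoint from $\bdy M$, of one of two kinds:
\begin{enumerate}
\item $U$ is a ball that meets $S$ in two disks.
\item $U$ meets $S$ in an annulus, and the closure of $H-U$ is isotopic to $H$.
\end{enumerate}
If $c$ is essential, the first claim gives (2). Otherwise $c$ and $c'$ bound disks $D$ and $D'$ in $S$. If these are disjoint, then $D\cup A\cup D'$ bounds a ball in $H$, which gives (1). If they are nested, say $D\subset D'$, let $U$ be the region bounded by $A\cup(D'-D)$. Removing $U$ from $H$ replaces the disk $D'$ of $S$ by the disk $A\cup D$. This is an isotopy, since $H$ is irreducible, and so we have (2).

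Now discard the components of $Z$ that lie in $U$, and the part of $\Phi$ on the $U$ side of $\alpha$. In case (1) the ball $U$ is a 2-handle attached along $A$, and we cap off $\alpha$ with its core. The submanifold $H$ is unchanged. In case (2) we cap off $\alpha$ with $E$, and make a new hole in $E$. The new submanifold is the closure of $H-U$, up to an isotopy near $A$. Its frontier differs from $S$ by replacing one annulus with another. So a remaining cusp curve that compresses in the new submanifold would have compressed in $H$. In both cases we have a new presentation. Its complexity is lower, because the discarded part of $\Phi$ is not a disk.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:summary}]
The first part is Theorem \ref{t:incompressible}. For the second, by Lemma \ref{l:both} we may assume that there is a presentation as in Lemma \ref{l:presentation}. Cutting $N$ along $\Phi$ gives the other side of $S$ cut along one disk for each hole. So $N$ is irreducible. Choose a refinement of polynomial size in which $Z$ is a subcomplex and $\Phi$ is pinned. Theorem \ref{t:incompressible} gives a homeomorphism $h$ of $N$, which we extend over $Z$ by the identity, such that $h(\Phi)$ is normal with exponentially bounded weight.

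The holes can be slid anywhere within their components, so we place them in normal disks next to $\bdy\Phi$. Then $h(S)$ is isotopic to the frontier of a regular neighborhood of $Z\cup h(\Phi^\circ)$. This surface consists of two parallel copies of each normal disk of $h(\Phi)$, apart from polynomially many flat triangles near $Z$. Lemma \ref{l:refine} completes the proof.
\end{proof}

\section{Thinning a Morse position}
\label{s:thinning}

The level spheres of a thin position can be compressible, so Theorem \ref{t:summary} does not apply to them directly. We replace them by a tree of spheres, while keeping track of the order of the critical points. Throughout, $L\subset S^3$ is a link with exterior $X$. Spheres are transverse to $L$, and we call one incompressible or strongly irreducible if its intersection with $X$ is.

\begin{dfn}
A {\it trivial piece} is a pair $(C,\tau)$, with a distinguished boundary sphere $\bdy_+C$, that is a boundary connected sum along $\bdy_+$ of two kinds of summands. One kind is a ball containing an unknotted arc, called a {\it bridge}. The other is a product $(S^2,\mbox{points})\times I$ with at least two points, where $\bdy_+$ is one end. The other ends of the products form $\bdy_-C$.
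\end{dfn}

We use two standard facts (see \cite{HS, TT}). Cutting a trivial piece along a compressing disk for $\bdy_+$ gives two trivial pieces. Gluing $\bdy_+$ of one trivial piece to a sphere in $\bdy_-$ of another gives a trivial piece.

\begin{dfn}
A {\it decomposition} of $L$ is a system of disjoint {\it thick} spheres $T_1,\dots,T_k$ and {\it thin} spheres, that cuts $(S^3,L)$ into trivial pieces as follows. Each $T_i$ is $\bdy_+$ of the two adjacent pieces, which are designated {\it lower} and {\it upper}. Their union is the {\it region} of $T_i$. Each thin sphere lies in $\bdy_-$ of the upper piece of some $T_i$ and of the lower piece of some $T_j$, with $i<j$. The {\it word} of the decomposition is $\mn^{a_1}\mx^{b_1}\cdots\mn^{a_k}\mx^{b_k}$, where $a_i$ and $b_i$ count the bridges in the lower and upper pieces of $T_i$.
\end{dfn}

The regions form a tree, so there are $k-1$ thin spheres. A Morse position of a non-split link gives a decomposition with the same word, by taking the level spheres at which $n_i$ is locally greatest or least.

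Write $\omega'\preceq\omega$ if $\omega$ is obtained from $\omega'$ by repeatedly replacing $\mx\mn$ with $\mn\mx$. Equivalently, the words have the same letters and $n_i(\omega')\le n_i(\omega)$ for all $i$. The following reassembly is close to that of \cite{HK}.

\begin{lem}
\label{l:realize}
If $L$ has a Morse position or a decomposition with word $\omega'\preceq\omega$, then it has a Morse position with word $\omega$.
\end{lem}

\begin{proof}
A minimum can always be pushed down along a descending arc that misses the link. So it suffices to realize the word of a decomposition. Construct a Morse function $f$ on $S^3$ that equals $i$ on $T_i$ and is constant on each thin sphere. On the lower piece of $T_i$, give $f$ one minimum for each bridge, and one critical point of index one for each boundary connected sum. Let each bridge have a single critical point, just below height $i$, and let the other arcs be monotone. Treat the upper pieces symmetrically. Then $f|L$ has the required word.

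Since there are $k-1$ thin spheres, $f$ has one fewer critical point of index one than it has minima. While there is more than one minimum, some point of index one has descending arcs that end at different minima. It can be cancelled against the higher of these by changing $f$ only near the two arcs \cite{laudenbach}. By general position the arcs miss $L$. Doing the same for the maxima, we reach a function with two critical points and the same restriction to $L$. This is a height function for $S^3$.
\end{proof}

The {\it complexity} of a decomposition is the list of the numbers $|T_i\cap L|$, in non-increasing order. Complexities are compared lexicographically, and are well ordered.

\begin{lem}
\label{l:thin}
Suppose $L$ is non-split. Consider a decomposition with word $\omega$, and suppose that no decomposition with word $\preceq\omega$ has lower complexity. Then
\begin{enumerate}
\item each thick sphere is strongly irreducible in its region, unless $k=1$ and $|T_1\cap L|=2$,
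\item the thin spheres are incompressible in $X$, and
\item $k\le|\omega|$, and each sphere meets $L$ at most $|\omega|$ times.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose the lower piece of $T_i$ is a product, bounded by a thin sphere that leads down to $T_j$. Delete this thin sphere and $T_i$, so that the upper piece of $T_i$ joins that of $T_j$. This moves some letters $\mx$ to the left and lowers the complexity. So no lower piece is a product, and by symmetry no upper piece is. If a piece is a ball with one bridge, then its thick sphere meets $L$ twice and is incompressible. The opposite piece then has a single summand too, and we are in the exceptional case. Otherwise every piece has at least two summands, and every thick sphere compresses on both sides. Counting summands gives $|\omega|+2(k-1)\ge4k$. Also, each sphere meets $L$ at most $\max_i n_i(\omega)$ times. This proves (3).

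Suppose a thick sphere $T$ has disjoint compressing disks $D_-$ below and $D_+$ above. Their boundaries cut $T$ into a disk $Q_1$ bounded by $\bdy D_-$, an annulus $Q_2$, and a disk $Q_3$. Each of these meets $L$; for $Q_2$ this is because $L$ is non-split. Replace $T$ by four thick spheres: first the two components of $T$ compressed along $D_-$, and then the two components of $T$ compressed along $D_+$. Between them insert, as thin spheres, the three components of $T$ compressed along both disks. The old lower and upper pieces are each cut in two, and the new pieces between them contain no bridges. So the word is unchanged. Each new thick sphere meets $L$ fewer times than $T$, a contradiction. This proves (1).

For (2) we use the argument of Casson and Gordon \cite{CG}, in the form of a sweepout. If a thin sphere is compressible, then some thin sphere has a compressing disk $\Delta$ in a single region. Let $T$ be the thick sphere of this region, and assume that $\bdy\Delta$ lies above $T$. The exterior of $L$ in each of the two pieces has a spine, made of $\bdy_-$, the annuli around the bridges, and at least one arc dual to a compressing disk. Between the spines, the exterior is swept out by copies $T_s$ of $T\cap X$.

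At every regular level some circle of $T_s\cap\Delta$ is essential in $T_s$. Otherwise $\Delta$ could be moved into the upper piece, where $\bdy_-$ is incompressible. An essential circle that is innermost on $\Delta$ bounds a compressing disk on one side of $T_s$. Circles at the same level, or on the two sides of a tangency, can be made disjoint in $T$. So by (1) this side is always the same. Near the lower spine all circles are meridians of its arcs, so it is the lower side. It follows that $\Delta$ misses the arcs of the upper spine. But then the circle near $\bdy\Delta$ bounds a lower compressing disk that misses a meridian of an upper arc. This contradicts (1).
\end{proof}

Least trunk does not by itself limit the number of critical points. The next result supplies the bound that was used in Corollary \ref{c:invariants}.

\begin{pro}
\label{p:trunk}
A link with a diagram of size $c$ has a Morse position of least trunk with $O(c^2)$ critical points.
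\end{pro}

\begin{proof}
The split summands of a link can be placed one above another, so we may assume that $L$ is non-split and is not the unknot. Say that a thin sphere joining $T_i$ to $T_j$ {\it spans} the indices strictly between $i$ and $j$. The trunk of the word of a decomposition is the maximum, over $i$, of the number of points in which $L$ meets $T_i$ and the thin spheres that span $i$. Among decompositions of least trunk, choose one of least complexity. Lemma \ref{l:thin} applies to it.

No thin sphere bounds a ball that meets $L$ in an unknotted arc. If one did, we could delete it and all the spheres inside it, turning the arc into a bridge. So the thin spheres are incompressible and $\bdy$-incompressible in $X$.

Suppose four thin spheres are parallel. We may take them to be consecutive. They then join five thick spheres in a chain, with indices $i_0,\dots,i_4$, and the three middle regions are products. If three consecutive indices are monotone, delete the middle thick sphere and one adjacent thin sphere. Otherwise we may assume by symmetry that $i_0<i_1>i_2<i_3>i_4$. Then $i_0<i_3$ or $i_4<i_1$. In the first case delete $T_{i_1}$, $T_{i_2}$ and two of the three thin spheres next to them, so that the third joins $T_{i_0}$ to $T_{i_3}$. In the second case treat $T_{i_2}$ and $T_{i_3}$ in the same way. Each surviving index that the remaining thin sphere spans was already spanned by one of the parallel spheres it replaces. So the trunk does not increase, while the complexity drops. This is a contradiction.

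The exterior $X$ can be triangulated with $O(c)$ tetrahedra \cite{HLP}. By Kneser--Haken finiteness (see \cite{matveev}), the thin spheres fall into $O(c)$ parallel classes. So there are $O(c)$ thick spheres, and each meets $L$ in $O(c)$ points. The word therefore has length $O(c^2)$, and Lemma \ref{l:realize} finishes the proof.
\end{proof}

\section{The certificate}
\label{s:certificate}

It remains to recognize trivial pieces. Let $C$ be a component of $S^3$ cut along spheres that all meet $L$, and let $T$ be one of its boundary spheres. Suppose that every component of $\tau=L\cap C$ is an arc with at least one end on $T$. Let $E$ be the exterior of $\tau$ in $C$, and let $T^\circ=T\cap E$.

We choose disjoint {\it test arcs} in $\bdy E$, with ends on $\bdy T^\circ$. For each arc of $\tau$ with both ends on $T$, take a spanning arc of the annulus around it. In each boundary sphere other than $T$, join the punctures in a chain by disjoint arcs. Extend each of these arcs, at both ends, along the annuli to $T$. The double of a test arc is a simple closed curve on the boundary of $DE$, the double of $E$ along $T^\circ$.

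\begin{lem}
\label{l:test}
The pair $(C,\tau)$ is a trivial piece with $\bdy_+C=T$ if and only if the double of every test arc is contractible in $DE$.
\end{lem}

\begin{proof}
If the piece is trivial, then $E$ is obtained from $T^\circ\times I$ by adding 2-handles. So each test arc is homotopic into $T^\circ$ relative to its ends, and its double is contractible.

Conversely, suppose the double of a test arc $a$ is contractible. By Dehn's lemma it bounds a disk, which meets $T^\circ$ in circles and in a single arc $a'$. Folding $DE$ onto $E$ shows that the simple closed curve $a\cup a'$ is contractible in $E$. So it bounds a disk in $E$. These disks can be made disjoint from one another by innermost circle and outermost arc surgery, keeping the test arcs fixed.

For an arc of $\tau$ with both ends on $T$, a neighborhood of the arc and its disk is a ball containing a bridge. For a boundary sphere other than $T$, a neighborhood of the sphere, the arcs of $\tau$ that end on it, and the disks of its chain is a product. Each of these neighborhoods has a disk as its frontier. What remains of $C$ misses $L$ and is bounded by a single sphere, so it is a ball.
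\end{proof}

We need three known results. Recognizing the 3-ball is in NP \cite{ivanov, schleimer}. Deciding whether a closed curve on the boundary of a triangulated 3-manifold is contractible is in NP \cite{CLMP}. A split link has a certificate, consisting of a normal sphere that separates its components \cite{HLP}. The resulting partition of the components can be read from the parity of the sphere's intersections with paths in the 1-skeleton.

\begin{proof}[Proof of Theorem \ref{t:words}]
A Morse position of a split union restricts to Morse positions of the summands. Conversely, positions of the summands can be placed side by side, with their critical points interleaved in any way. So the certificate begins by splitting the link into sublinks, and dividing the letters of $\omega$ among them. Each sublink inherits a diagram. It is therefore enough to describe a certificate that is sound for every link $L$, and that exists when $L$ is non-split and has a Morse position with word $\omega$. In what follows, ``polynomial'' refers to the size of the diagram and the length of $\omega$.

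From the diagram, construct a triangulation of $X$ of polynomial size, in which $|\omega|^2$ disjoint meridians on each boundary torus are normal and together meet each edge at most once. The certificate consists of the following.
\begin{enumerate}
\item The coordinates of a normal surface $P\subset X$, possibly empty, whose boundary consists of some of these meridians. Proposition \ref{p:cut} triangulates the components $X_1,\dots,X_k$ of $X$ cut along $P$. The certificate specifies their order.
\item For each $i$, a refinement of the triangulation of $X_i$, with certificates that the old tetrahedra are balls.
\item For each $i$, the coordinates of a pinned normal surface $S_i$ in this refinement, and a choice of its upper side. Proposition \ref{p:cut} triangulates the two sides.
\item For each side of each $S_i$, certificates that the doubles of the test arcs are contractible.
\end{enumerate}

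The verifier first checks that $P$ and the $S_i$ are pinned, that each $S_i$ is connected, and that all their components are planar with meridional boundary. These surfaces then cap off to disjoint spheres in $S^3$. It checks that the refinements are valid, and that every component of $L$ in every piece is an arc with an end on the thick sphere. It checks that each component of $P$ joins the upper side of some $S_i$ to the lower side of some $S_j$ with $i<j$. It then constructs the test arcs and the doubles, and checks the certificates in (4). By Lemma \ref{l:test}, the spheres form a decomposition. Finally it counts the bridges in each piece, and checks that the resulting word is $\preceq\omega$. All of this takes polynomial time. If the checks succeed, Lemma \ref{l:realize} shows that $L$ has a Morse position with word $\omega$.

Now suppose $L$ is non-split and has such a position. Choose a decomposition of least complexity among those with word $\preceq\omega$, so that Lemma \ref{l:thin} applies. Let $P$ be the intersection of the thin spheres with $X$. It is incompressible and has at most $|\omega|^2$ boundary curves, so we may isotope $\bdy P$ onto some of the chosen meridians. The manifold $X$ is irreducible. By Theorem \ref{t:summary}, after a homeomorphism fixed on $\bdy X$, the surface $P$ is normal and its coordinates have polynomially many digits. This homeomorphism extends to $(S^3,L)$, and takes our decomposition to one with the same word.

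Each $X_i$ is irreducible, and has a triangulation of polynomial size. The surface $S_i=T_i\cap X$ is planar, and is either strongly irreducible in $X_i$ or an incompressible annulus. Its boundary consists of at most $|\omega|$ meridians, so it is pinned after an isotopy and a refinement of polynomial size. Apply Theorem \ref{t:summary} once more. The resulting homeomorphisms are fixed on $\bdy X_i$, so they can be performed independently, and they extend to $(S^3,L)$. This provides (1), (2) and (3). The pieces are trivial, so Lemma \ref{l:test} provides (4).
\end{proof}

\section{Questions and Conjectures}

Corollary \ref{c:complete} depends on links with many components, and all of the links used there have the least possible bridge number.

\begin{quest}
Is it NP-hard to bound the bridge number or the width of a link from above? Is any of the three problems of Corollary \ref{c:invariants} NP-hard for knots?
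\end{quest}

We conjecture that the answer is yes in every case.

\begin{quest}
Does Theorem \ref{t:summary} hold for pinned, topologically minimal surfaces of higher index?
\end{quest}

The local classification of \cite{bachman} suggests that such surfaces again have positions with small guts. What is missing is an analogue of Section \ref{s:trade}. There we used the fact that one compressing curve meets every compressing disk on the opposite side, and this fails in higher index.

\begin{quest}
Does every link with a diagram of size $c$ have a thin position that can be drawn with polynomially many crossings in $c$, as seen from the side?
\end{quest}

Our certificate describes a thin position only through normal surfaces of exponential weight, so it does not answer this.

\end{document}
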